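\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\innt}{\operatorname{int}}

\begin{document}
\title[Hyperbolic linked twist maps]{The Bernoulli property of hyperbolic linked twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a toral linked twist map is Bernoulli as soon as the product of the strengths of its twists exceeds $4$. This constant cannot be lowered. We also prove Wojtkowski's 1980 conjecture on planar linked twist maps. Both results come from a local ergodic theorem for piecewise smooth homeomorphisms, based on the Tail Bound of Del Magno and Markarian.
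\end{abstract}

\maketitle

This paper deals with linked twist maps, which are compositions of two area-preserving twists supported on annuli that cross each other. They are among the oldest explicit non-uniformly hyperbolic systems, and are a standard model of mixing in laminar flows \cite{sow}. Simple conditions under which their Lyapunov exponents are non-zero have been known since the early 1980s. Whether the same conditions imply ergodicity has remained open. Our main result (Theorem \ref{th:LTM}) gives the Bernoulli property under conditions of this kind on any oriented surface, for any number of annuli, and for twists that need be neither linear nor monotone. It settles the two classical cases of the question.

The first case is that of the torus. Let $\alpha,\beta>0$ be the strengths of the twists. Twists that reinforce each other were treated by Burton and Easton \cite{be}, Wojtkowski \cite{w80} and Przytycki \cite{pr}. For opposite twists, the exponents are non-zero when $\alpha\beta>4$, but Przytycki \cite{pr} obtained the Bernoulli property only for $\alpha\beta>C\approx17.24445$ and twists of at least two turns. For linear twists, Pathak \cite{pa} reached $\alpha\beta\ge12.04$ with any number of turns, and recorded the expectation that $\alpha\beta>4$ is enough. Myers Hill \cite{mh} treated a class of linear maps with weak shears, near the critical value. We prove that $\alpha\beta>4$ is always enough (Corollary \ref{co:torus}). The endpoint $\alpha\beta=4$ is not covered.

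The second case is that of two round annuli in the plane. Wojtkowski \cite{w80} found a condition under which the ergodic components have positive measure, and conjectured that it implies the K-property. Springham and Wiggins \cite{sw} confirmed this for linear twists and one choice of the radii; see also \cite{sp}, and the account of Przytycki's work on other surfaces in \cite[Section 2]{sw}. We prove the conjecture (Corollary \ref{co:plane}).

The earlier proofs show that the image of a local unstable curve eventually crosses the preimage of a local stable curve. The obstacle is that these curves may fold back at every singularity, so that a long curve can have a small diameter. We do not follow curves past their folds. We use instead the main idea of the local ergodic theorem (LET) of Del Magno and Markarian \cite{dm}: the cone field has to be given only on an open set $U$, and the cuts made by singularities outside $U$ are controlled by counting returns to $U$ and by a contraction condition. This yields a Tail Bound, from which we deduce that every invariant set has finite perimeter in $U$. Since the map is continuous, the boundary of such a set is itself invariant, and hyperbolicity forces it to have zero area. The outcome is a LET for piecewise smooth homeomorphisms in every dimension (Theorem \ref{th:LET}), with no hypothesis on the alignment or the iterates of the singular set.

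Several ingredients have a longer history. The Tail Bound goes back to Sinai \cite{s}, Sinai and Chernov \cite{sc} and Liverani and Wojtkowski \cite{lw}, who adapted Hopf's argument \cite{h} to maps with singularities. Monotone quadratic forms were developed by Lewowicz \cite{le}, Wojtkowski \cite{w85} and Markarian \cite{ma}. The idea that a hypersurface cannot separate ergodic components because its area would grow is taken from work of Chernov and Sim\'anyi \cite{cs} on smooth hypersurfaces in billiards. We also rely on the Katok--Strelcyn theory \cite{ks} and on the structure theorem of De Giorgi and Federer \cite{afp}.

Section \ref{se:basic} contains the definitions, and Section \ref{se:hyp} the hyperbolic estimates. In Section \ref{se:statements}, we state the two theorems, derive their corollaries and discuss the hypotheses. The LET is proved in Section \ref{se:proof}, and is applied to linked twist maps in Section \ref{se:ltm}.

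\section{Basic definitions}\label{se:basic}

Throughout, $M$ is a closed smooth Riemannian manifold of dimension $m\ge2$, with distance $d$, volume $\mu$ and $(m-1)$-dimensional Hausdorff measure $\cH$. The open $\ep$-neighborhood of $A\subset M$ is denoted by $A(\ep)$. `Almost every' refers to $\mu$ unless another measure is named.

\subsection{Piecewise smooth homeomorphisms}

\begin{definition}
A compact set $A\subset M$ is \emph{thin} if there is $C$ such that $\mu(A(\ep))\le C\ep$ for all $\ep>0$.
\end{definition}

Compact subsets of $C^1$ hypersurfaces are thin. So are finite unions, closed subsets and bi-Lipschitz images of thin sets.

\begin{definition}
A homeomorphism $T$ of $M$ preserving $\mu$ is \emph{piecewise smooth} if $M$ is covered by finitely many compact sets $M_i$ with thin boundary such that $T$ agrees on $M_i$ with a $C^2$ diffeomorphism $T_i$ from a neighborhood of $M_i$ onto an open subset of $M$. We call the $M_i$ \emph{pieces} and the $T_i$ \emph{branches}.
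\end{definition}

\begin{lemma}\label{le:lip}
A piecewise smooth homeomorphism is bi-Lipschitz. Inverses and compositions of such maps are piecewise smooth.
\end{lemma}

\begin{proof}
Let $C$ bound $\|DT_i\|$ on $M_i$ for all $i$, and let $\gamma$ be a unit speed geodesic. For $s$ close to $t$, every piece containing $\gamma(s)$ contains $\gamma(t)$. Hence
\[
\limsup_{s\to t}\frac{d(T\gamma(s),T\gamma(t))}{|s-t|}\le C\qquad\text{for every }t,
\]
and $T$ is $C$-Lipschitz. The same argument applies to $T^{-1}$ with the sets $TM_i$, whose boundaries $T\partial M_i$ are therefore thin. If $T'$ has pieces $M'_j$, then the sets $M_i\cap T^{-1}M'_j$ are pieces for $T'\circ T$.
\end{proof}

\subsection{Sections and quadratic forms}

\begin{definition}
A \emph{section} of $T$ is a triple $(U,\cS,\cQ)$ such that
\begin{enumerate}
\item $U\subset M$ is open and non-empty;
\item $\cS$ is a thin set containing $\partial U$ and all the sets $\partial M_i$ and $T\partial M_i$;
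\item $\cQ$ is a family of quadratic forms $\cQ_x$ on $T_xM$, $x\in U\setminus\cS$;
\item $U\setminus\cS$ is a disjoint union of finitely many open sets $U_j$, and the restriction of $\cQ$ to $U_j$ extends to a continuous family of non-degenerate forms on $\overline{U_j}$.
\end{enumerate}
An \emph{excursion} is an orbit segment $x,Tx,\dots,T^nx$, $n\ge1$, that avoids $\cS$ and meets $U$ exactly at the times $0$ and $n$.
\end{definition}

We put $\Omega=\bigcup_{k\in\Z}T^kU$. Let $U_\infty$ be the set of points of $U$ that return to $U$ infinitely often under both $T$ and $T^{-1}$. For $x\in U_\infty$, the times of the visits to $U$ are denoted by
\[
\dots<t_{-1}(x)<t_0(x)=0<t_1(x)<\dots.
\]
The first return map $T_Ux=T^{t_1(x)}x$ is a bijection of $U_\infty$ preserving $\mu$. Let $U_*$ be the set of points of $U_\infty$ whose orbit avoids $\cS$. It has full measure in $U$.

\subsection{Sets of finite perimeter}

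The \emph{essential boundary} $\partial_eE$ of a measurable set $E$ is the set of points where both $E$ and $M\setminus E$ have positive upper density. It is a Borel set, it depends only on the class of $E$ (mod 0), and $\partial_e(TE)=T\partial_eE$ for every bi-Lipschitz homeomorphism $T$. The next proposition collects Remark 3.25 and Theorems 3.59, 3.61 and 2.91 of \cite{afp}, transferred to $M$ by means of charts.

\begin{proposition}\label{pr:gmt}
Let $E\subset M$ be measurable.
\begin{enumerate}
\item If $\int_C|1_E(y+h)-1_E(y)|\,dy=O(|h|)$ for every compact subset $C$ of every chart, then $E$ has finite perimeter.
\item If $E$ has finite perimeter, then $\partial_eE$ is countably $\cH$-rectifiable and $\cH(\partial_eE)<\infty$. If moreover $V$ is open and connected and $\cH(\partial_eE\cap V)=0$, then $1_E$ is a.e.\ constant on $V$.
\item Let $\Gamma$ be a countably $\cH$-rectifiable Borel set with $\cH(\Gamma)<\infty$, and let $\nu_x$ be a unit covector annihilating its approximate tangent space at $x$. If $\Phi$ is a $C^1$ diffeomorphism defined near $\Gamma$, then
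\[
\cH(\Phi\Gamma)=\int_\Gamma|\det D_x\Phi|\,\|\nu_x\circ(D_x\Phi)^{-1}\|\,d\cH(x).
\]
\end{enumerate}
\end{proposition}

\subsection{Linked twist maps}\label{su:ltm}

Here $M$ is an oriented surface with area form $\omega$. An \emph{annulus} is a subset $\{I_0\le I\le I_1\}$ of an open cylinder in $M$ with smooth coordinates $(\theta,I)$ such that $\theta\in\R/\ell\Z$ for some $\ell>0$ and $\omega=d\theta\wedge dI$. Its \emph{circles} are the level sets of $I$. A \emph{twist} of the annulus is a map
\[
(\theta,I)\mapsto(\theta+f(I),I),
\]
where $f$ is continuous, is $C^2$ on each of finitely many closed intervals covering $[I_0,I_1]$, and satisfies $f(I_0),f(I_1)\in\ell\Z$. A twist fixes the boundary of its annulus pointwise.

\begin{definition}
Let $P$ be a non-empty finite union of disjoint annuli, and let $F$ be a twist on each of them and the identity elsewhere. We use the letters $\theta,I,f$ on all the annuli of $P$. Let $R$ and $G$ be a second such pair, with the letters $\varphi,J,g$. Suppose that $P\cup R$ is connected and that $dI\wedge dJ\ne0$ on $P\cap R$. Then $T=G\circ F$ is called a \emph{linked twist map}.
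\end{definition}

The maps $F$ and $G$ are piecewise smooth homeomorphisms, and hence so is $T$. Since $d\theta\wedge dI=d\varphi\wedge dJ$, there are smooth functions $a_P,a_R,b$ on $P\cap R$, with $b\ne0$, such that
\begin{equation}\label{eq:ab}
d\theta=a_P\,dI+b\,dJ,\qquad d\varphi=a_R\,dJ-b\,dI.
\end{equation}

\begin{definition}
The \emph{strengths} of $F$ and $G$ are
\[
\alpha=\inf\big(|f'(I(z))|-|a_P(z)-a_P(z')|\big),\quad
\beta=\inf\big(|g'(J(z))|-|a_R(z)-a_R(z')|\big).
\]
The infima are taken over the pairs $z,z'\in P\cap R$ lying on the same circle of $P$, respectively of $R$, on which the derivative exists. We call $T$ \emph{co-twisting} if $f'$ has one sign on all of $P$, and $g'$ has the opposite sign on all of $R$.
\end{definition}

\section{Sufficient sections and non-uniform hyperbolicity}\label{se:hyp}

Let $T$ be a piecewise smooth homeomorphism. The following notion plays the role that sufficient points have in \cite{dm}.

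\begin{definition}
A section $(U,\cS,\cQ)$ is \emph{sufficient} if there is $c>0$ such that
\begin{equation}\label{eq:suff}
\cQ(D_xT^nu)-\cQ(u)\ge c\big(\|u\|^2+\|D_xT^nu\|^2\big)
\end{equation}
for every excursion $x,\dots,T^nx$ and every $u\in T_xM$.
\end{definition}

In this case $(U,\cS,-\cQ)$ is a sufficient section of $T^{-1}$. Thus every statement below has a time-reversed version with the same constants. We fix a sufficient section and a number $q>c$ such that $|\cQ(u)|\le q\|u\|^2$ for all $u$, and set
\[
\lambda=\sqrt{1-c/q},\qquad K_0=\sqrt{2q/c}.
\]

\begin{lemma}\label{le:contract}
Let $x,\dots,T^{t_k}x$ be a concatenation of $k\ge1$ excursions, visiting $U$ at the times $0=t_0<\dots<t_k$. Let $u\in T_xM$ and $u_i=D_xT^{t_i}u$. If $\cQ(u_k)\le0$, then $\cQ(u)\le-c\|u\|^2$ and
\[
\|u_i\|+\|u_{i+1}\|\le K_0\lambda^i\|u\|\qquad\text{for }0\le i<k.
\]
\end{lemma}

\begin{proof}
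Put $p_i=-\cQ(u_i)$. By \eqref{eq:suff},
\[
p_i\ge p_{i+1}+c(\|u_i\|^2+\|u_{i+1}\|^2).
\]
As $p_k\ge0$, all the $p_i$ are non-negative, and $p_0\ge c\|u\|^2$. Moreover $p_{i+1}\le p_i-c\|u_i\|^2\le\lambda^2p_i$. Therefore $\|u_i\|^2+\|u_{i+1}\|^2\le p_i/c\le(q/c)\lambda^{2i}\|u\|^2$.
\end{proof}

\begin{lemma}\label{le:exponents}
The Lyapunov exponents of $T$ are non-zero a.e.\ on $\Omega$. For a.e.\ $x\in U$, every vector $u$ of the stable space $E^s_x$ satisfies
\[
\cQ(u)\le-c\|u\|^2\qquad\text{and}\qquad\|D_xT^{t_k(x)}u\|\le K_0\lambda^{k-1}\|u\|\quad\text{for }k\ge1.
\]
The same holds on the unstable space $E^u_x$ with $-\cQ$ and $t_{-k}$.
\end{lemma}

\begin{proof}
The return time is integrable on $U$, so $t_k(x)/k$ has a finite limit as $k\to\pm\infty$ for a.e.\ $x\in U_*$. Take such an $x$ at which Oseledets' theorem holds. Let $u\neq0$ and $u_k=D_xT^{t_k(x)}u$.

If $\cQ(u_k)\ge0$ for some $k$, then the reversed Lemma \ref{le:contract} gives $\|u_k\|\le K_0\lambda^{l-k-1}\|u_l\|$ for $l>k$. So $u$ grows exponentially in the future. In the same way, $u$ grows exponentially in the past if $\cQ(u_k)\le0$ for some $k$. One of the two cases always occurs, so no exponent vanishes. If $u\in E^s_x$, the first case is excluded. Then $\cQ(u_k)<0$ for all $k$, and Lemma \ref{le:contract} gives both inequalities.
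\end{proof}

On $M\setminus\cS$, the maps $T$ and $T^{-1}$ are $C^2$ with bounded first and second derivatives, and $\mu(\cS(\ep))\le C\ep$. Hence Conditions 1.1--1.3 of \cite{ks} hold. Together with Lemma \ref{le:exponents}, Parts I and II of \cite{ks} give the following.

\begin{proposition}\label{pr:ks}
There are an invariant set $\Lambda\subset\Omega\setminus\cS$ of full measure in $\Omega$ and embedded open $C^1$ discs $V^s_y,V^u_y$ through $y$, depending measurably on $y\in\Lambda$, with these properties.
\begin{enumerate}
\item $V^s_y$ is tangent to $E^s_y$ at $y$, and $d(T^ny,T^nz)\to0$ as $n\to+\infty$ for $z\in V^s_y$. The same holds for $V^u_y$ and $E^u_y$ as $n\to-\infty$.
\item If $\mu(Z)=0$, then $Z\cap V^u_y$ has zero volume in $V^u_y$ for a.e.\ $y$.
\item Let $D$ be a $C^1$ submanifold, and let $Z\subset D$ have zero volume in $D$. The points $y$ such that $\dim V^s_y+\dim D=m$ and $V^s_y$ meets $D$ transversally at a point of $Z$ form a set of zero measure.
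\item $\Omega$ is (mod 0) a countable union of ergodic components of positive measure. Each of them is a union of finitely many disjoint sets $B_1,\dots,B_N$, cyclically permuted by $T$, such that $T^N|_{B_i}$ is Bernoulli.
\end{enumerate}
\end{proposition}

Claims (2) and (3) are the usual consequences of Fubini's theorem and of the absolute continuity of the holonomy maps. Claim (4) is \cite[Part II, Theorem 13.1]{ks}, combined with \cite{ch,ow} for the passage from the K-property to the Bernoulli property. We refer to the sets $B_i$ as \emph{Bernoulli components}.

\section{The ergodic theorems}\label{se:statements}

The two theorems of this section are proved in Sections \ref{se:proof} and \ref{se:ltm}. Their corollaries are proved here.

\begin{theorem}[LET]\label{th:LET}
Let $T$ be a piecewise smooth homeomorphism with a sufficient section $(U,\cS,\cQ)$ that satisfies the following conditions.
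\begin{description}
\item[C1 (Contraction)] There is $C_0\ge1$ such that for every excursion $x,\dots,T^nx$ and every $u\in T_xM$,
\[
\|D_xT^ju\|\le C_0\big(\|u\|+\|D_xT^nu\|\big)\qquad\text{for }0\le j\le n.
\]
\item[C2 (Recurrence)] $\cH(U\setminus U_\infty)=0$.
\end{description}
Then every connected component of $U$ lies (mod 0) in one Bernoulli component of $T$.
\end{theorem}

\begin{corollary}\label{co:LET}
\begin{enumerate}
\item If the hypotheses of Theorem \ref{th:LET} hold and $\Omega$ is connected, then $T|_\Omega$ is Bernoulli.
\item If $M$ is connected and $T$ has a sufficient section with $U=M$, then $T$ is Bernoulli.
\end{enumerate}
\end{corollary}

\begin{proof}
Each point of $\Omega$ has a neighborhood of the form $T^kU'$, where $U'$ is a component of $U$. This neighborhood lies (mod 0) in one Bernoulli component. The component so assigned to the point is locally constant, and hence constant on $\Omega$. So $\Omega$ is a single Bernoulli component, which proves (1). If $U=M$, then all excursions have $n=1$ and $U_\infty=M$. Thus C1 and C2 hold, and (2) follows.
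\end{proof}

Part (2) extends the ergodicity of conservative Anosov diffeomorphisms to piecewise smooth homeomorphisms. We now come to the main result.

\begin{theorem}\label{th:LTM}
Let $T$ be a linked twist map with strengths $\alpha,\beta>0$. Suppose that
\begin{enumerate}[(i)]
\item $T$ is co-twisting, or
\item $\alpha\beta>4\max_{P\cap R}b^2$.
\end{enumerate}
Then the restriction of $T$ to $P\cup R$ is Bernoulli.
\end{theorem}

\begin{corollary}\label{co:torus}
On $\R^2/\Z^2$, let $F(x,y)=(x+f(y),y)$ be a twist of a horizontal annulus $P$, and let $G(x,y)=(x,y+g(x))$ be a twist of a vertical annulus $R$. If
\[
\inf|f'|\cdot\inf|g'|>4,
\]
then $G\circ F$ is Bernoulli on $P\cup R$.
\end{corollary}

\begin{proof}
Take $(\theta,I)=(x,y)$ and $(\varphi,J)=(y,-x)$. Then $a_P=a_R=0$ and $b=-1$. Hence $\alpha=\inf|f'|$, $\beta=\inf|g'|$, and (ii) holds.
\end{proof}

\begin{remark}
The constant $4$ is optimal. Let $\alpha,\beta>0$ with $\alpha\beta<4$. Take $P=\{|y|\le h\}$ and $R=\{|x|\le h\}$ with $h<\min\{1/2,1/\alpha,1/\beta\}$. Choose smooth odd functions $f,g$ such that $f(h)=1$, $g(h)=-1$, $f'\ge\alpha$ and $g'\le-\beta$, with equality near $0$. Near the origin, $G\circ F$ is linear with trace $2-\alpha\beta\in(-2,2)$. It preserves small ellipses, and so is not ergodic.
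\end{remark}

Next, let $P$ and $R$ be intersecting round annuli in the plane whose circles cross transversally at every point of $P\cap R$. Let $(r_1,\theta_1)$ and $(r_2,\theta_2)$ be counterclockwise polar coordinates about their centers, and let $\bar r_1,\bar r_2$ be their outer radii. Let $F$ add $f(r_1)$ to $\theta_1$ and let $G$ add $g(r_2)$ to $\theta_2$, both maps being twists. Denote by $\gamma\in(0,\pi/2]$ the angle between the two circles through a point of $P\cap R$, and set
\[
\eta_i=\max_{P\cap R}\frac{\cot\gamma}{r_i},\qquad c_1=\inf|f'|,\qquad c_2=\inf|g'|.
\]

\begin{corollary}\label{co:plane}
Suppose that $c_1>2\eta_1$ and $c_2>2\eta_2$. Then $G\circ F$ is Bernoulli on $P\cup R$ in each of the following cases:
\begin{enumerate}
\item one of $f,g$ is increasing and the other is decreasing;
\item $(c_1-2\eta_1)(c_2-2\eta_2)>4\bar r_1\bar r_2\max_{P\cap R}(r_1r_2\sin\gamma)^{-2}$.
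\end{enumerate}
\end{corollary}

\begin{proof}
Place $P\cup R$ in a large flat torus, oriented clockwise. Take $(\theta,I)=(\theta_1,r_1^2/2)$ and $(\varphi,J)=(\theta_2,r_2^2/2)$. Along a circle of $R$ we have $|r_1\,d\theta_1/dr_1|=\cot\gamma$, so $|a_P|=r_1^{-2}\cot\gamma\le\eta_1/r_1$. Since $df/dI=f'(r_1)/r_1$, we get $\alpha\ge(c_1-2\eta_1)/\bar r_1$. Likewise $\beta\ge(c_2-2\eta_2)/\bar r_2$. Finally $\omega=b\,dJ\wedge dI$ gives $|b|=(r_1r_2\sin\gamma)^{-1}$. Thus (1) implies (i), and (2) implies (ii).
\end{proof}

Case (1) is Wojtkowski's conjecture. See \cite[Section 3]{sw}, where the cotangent is to be read in absolute value.

We close the section by comparing the hypotheses of Theorem \ref{th:LET} with Conditions L1--L4 of \cite{dm}.

\subsubsection*{\bf The map}
Our maps are continuous and have bounded derivatives, which excludes billiards. On the other hand, they need not be symplectic. As in \cite{dm}, the form $\cQ$ is given only on an open set. For linked twist maps, this set is the interior of $P\cap R$, the only place where both $dI$ and $dJ$ are available.

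\subsubsection*{\bf Regularity and alignment}
Conditions L1 and L2 have no counterpart here. Their role is taken over by the continuity of $T$ in Subsection \ref{su:boundary}.

\subsubsection*{\bf C1 and C2}
Condition C1 corresponds to the Contraction condition L4. Condition C2 replaces the Sinai--Chernov Ansatz L3. For linked twist maps, the set $U\setminus U_\infty$ is empty.

\section{Proof of the local ergodic theorem}\label{se:proof}

Fix $N\ge1$ and a measurable set $A$ with $T^NA=A$ (mod 0). We will show that $1_A$ is a.e.\ constant on each component of $U$. Put $K=C_0K_0$. We use repeatedly that a ball disjoint from $\cS$ is either contained in one of the sets $U_j$ or disjoint from $U$, because balls are connected.

\subsection{Reference neighborhoods}

\begin{definition}
An embedded $C^1$ submanifold $W\subset U\setminus\cS$ without boundary is an \emph{s-manifold of size $r$ at} $y\in W$ if
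\begin{enumerate}
\item $\cQ(u)\le-c\|u\|^2$ for every vector $u$ tangent to $W$,
\item $\dim W$ is the negative index of $\cQ_y$,
\item some compact subset of $W$ contains all the paths in $W$ that start at $y$ and have length at most $r$.
\end{enumerate}
Replacing $\cQ$ by $-\cQ$, we obtain the notion of a \emph{u-manifold}.
\end{definition}

\begin{lemma}\label{le:cross}
There are $L\ge1$ and $\delta_0>0$ with the following property. Let $0<\delta<\delta_0$, and let $x\in U$ satisfy $d(x,\cS)\ge L\delta$. If $y,y'\in B(x,\delta)$, then every s-manifold $W$ of size $L\delta$ at $y$ and every u-manifold $W'$ of size $L\delta$ at $y'$ have complementary dimensions and meet transversally at some point.
\end{lemma}

\begin{proof}
The forms $\cQ_x$ are uniformly bounded and uniformly non-degenerate. So there is $\Theta\ge1$ such that for each $x\in U\setminus\cS$, the space $T_xM$ has linear coordinates $v=(v^+,v^-)$ with
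\[
\cQ_x(v)=|v^+|^2-|v^-|^2,\qquad\Theta^{-1}\|v\|\le|v|\le\Theta\|v\|.
\]
Through $\exp_x$, we use them as coordinates near $x$. Since $\cQ$ is uniformly continuous on each $U_j$, there are $r_0>0$ and $\kappa\in(0,1)$, independent of $x$, such that the following holds on every ball $B(x,r)$ with $r<r_0$ that misses $\cS$. The Euclidean and Riemannian norms differ by a factor of at most $2\Theta$. Moreover, vectors tangent to s-manifolds satisfy $|v^+|\le\kappa|v^-|$, and vectors tangent to u-manifolds satisfy $|v^-|\le\kappa|v^+|$. The signature of $\cQ$ is constant on such a ball. Set
\[
\rho=\frac{2\Theta\delta}{1-\kappa},\qquad L=\frac{12\Theta^2}{1-\kappa},\qquad\delta_0=\frac{r_0}{L}.
\]
Then $L\delta=6\Theta\rho$, and the box $\{|v^+|\le\rho,\ |v^-|\le\rho\}$ lies in $B(x,L\delta)$.

The projection $v\mapsto v^-$ is a local diffeomorphism on $W\cap B(x,L\delta)$, and the coordinates $(y^+,y^-)$ of $y$ have norm less than $\Theta\delta$. Take a segment from $y^-$ to a point of $\{|v^-|\le\rho\}$, and lift it to $W$ starting at $y$. As long as the lift is defined, it satisfies
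\[
|v^+|\le\Theta\delta+\kappa(\rho+\Theta\delta)<\rho.
\]
Its Euclidean length is at most $3\rho$, so its Riemannian length is at most $L\delta$. It therefore stays in a compact subset of $W$ and in the box, and extends to the whole segment.

These lifts form the graph of a $C^1$ map $\psi:\{|v^-|\le\rho\}\to\{|v^+|<\rho\}$ with $\|D\psi\|\le\kappa$. In the same way, $W'$ contains the graph of a map $\psi':\{|v^+|\le\rho\}\to\{|v^-|<\rho\}$ with $\|D\psi'\|\le\kappa$. The fixed point of the contraction $\psi'\circ\psi$ gives a point of $W\cap W'$. The intersection is transversal because $\kappa<1$.
\end{proof}

\subsection{Tail Bound}

\begin{definition}
Let $Y^+_\delta$ be the set of $y\in U_*$ such that
\[
d(T^jy,\cS)<2K\lambda^k\delta\qquad\text{for some }k\ge0\text{ and }t_k(y)\le j\le t_{k+1}(y).
\]
Define $Y^-_\delta$ in the same way using $T^{-1}$, and let $Y_\delta=Y^+_\delta\cup Y^-_\delta$.
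\end{definition}

The proof of the next proposition is the disjointness argument of the Tail Bound in \cite{dm} and \cite[Section 13]{lw}. Those papers need a bound $o(\delta)$ for the distant singularities. We need only a bound $O(\delta)$, but for all the singularities together.

\begin{proposition}[Tail Bound]\label{pr:tb}
There is $C_1$ such that $\mu(Y_\delta)\le C_1\delta$ for all $\delta>0$.
\end{proposition}

\begin{proof}
The sets $\Delta_j=T^j\{y\in U_*:t_1(y)\ge j\}$, $j\ge1$, are pairwise disjoint. Indeed, suppose that $T^jy=T^iy'$ with $y,y'\in U_*$ and $1\le i<j\le t_1(y)$. Then $T^{j-i}y\in U$ and $0<j-i<t_1(y)$, which is impossible.

For a measurable set $Z$, let $E(Z)$ be the set of $y\in U_*$ such that $T^jy\in Z$ for some $0\le j\le t_1(y)$. Since $T$ preserves $\mu$,
\[
\mu(E(Z))\le\mu(Z)+\sum_{j\ge1}\mu(\Delta_j\cap Z)\le2\mu(Z).
\]
Now $Y^+_\delta=\bigcup_{k\ge0}T_U^{-k}E\big(\cS(2K\lambda^k\delta)\big)$. As $T_U$ preserves $\mu$ and $\mu(\cS(\ep))\le C\ep$, we obtain $\mu(Y^+_\delta)\le4CK\delta/(1-\lambda)$. The set $Y^-_\delta$ obeys the same bound.
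\end{proof}

\subsection{Long stable and unstable manifolds}

\begin{lemma}\label{le:size}
Let $\delta>0$. For a.e.\ $y\in U\setminus Y_\delta$, there are $n>0$ and an s-manifold $W$ of size $\delta$ at $y$ such that $W,TW,\dots,T^nW$ avoid $\cS$ and $T^nW$ is an open subset of $V^s_{T^ny}$. The time-reversed statement holds for u-manifolds.
\end{lemma}

\begin{proof}
For $w\in\Lambda\cap U$, consider the radii $r\le1$ such that the intrinsic ball of radius $r$ about $w$ in $V^s_w$ is relatively compact in $V^s_w$, lies in $U\setminus\cS$, and has $\cQ\le0$ on its tangent spaces. Let $r(w)$ be their supremum. This is a measurable function, and it is positive a.e.\ by Lemma \ref{le:exponents} and continuity. By Poincar\'e recurrence, $\limsup_{k\to\infty}r(T_U^ky)>0$ for a.e.\ $y$.

Take such a point $y\in U_*\setminus Y_\delta$ at which Lemma \ref{le:exponents} holds, and write $t_i=t_i(y)$. Choose $k\ge1$ with $r(T_U^ky)>2K\lambda^{k-1}\delta$, and put $n=t_k$. For $0\le j\le n$, let $\ep_j=K\lambda^i\delta$, where $i$ is the largest index such that $i\le k-1$ and $t_i\le j$. Let $D$ be the open intrinsic ball of radius $2\ep_n$ about $T^ny$ in $V^s_{T^ny}$, and define
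\[
O=\{z:d(T^jz,T^jy)<2\ep_j\text{ for }0\le j\le n\},\qquad W=O\cap T^{-n}D.
\]
Since $y\notin Y_\delta$, the balls $B(T^jy,2\ep_j)$ miss $\cS$. Hence $T^n$ is a diffeomorphism on the open set $O$. Moreover, for $z\in O$, the segment $z,\dots,T^nz$ is a concatenation of $k$ excursions with the same times $t_0,\dots,t_k$.

Thus $W$ is a $C^1$ submanifold, and Lemma \ref{le:contract} applies to each of its tangent vectors $u$. With C1, it gives
\[
\cQ(u)\le-c\|u\|^2,\qquad\|DT^ju\|\le\frac{\ep_j}{\delta}\|u\|\quad\text{for }0\le j\le n.
\]
The dimension of $W$ is $\dim E^s_y$, which is the negative index of $\cQ_y$ by Lemma \ref{le:exponents}. Finally, take a path in $W$ that starts at $y$ and has length at most $\delta$. Its image under $T^j$ has length at most $\ep_j$. So the path lies in
\[
\{z:d(T^jz,T^jy)\le\ep_j\text{ for }0\le j\le n\}\cap T^{-n}D',
\]
where $D'\subset D$ is the closed intrinsic ball of radius $\ep_n$. This is a compact subset of $W$.
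\end{proof}

\subsection{The Hopf argument}

Choose continuous functions converging to $1_A$ in $L^1$. Their forward and backward Birkhoff averages under $T^N$ exist and agree a.e., and converge to $1_A$ in $L^1$. Passing to a subsequence, we may assume that they converge a.e. Let $X$ be a $T$-invariant set of full measure on which all this holds. Asymptotic orbits give the same average to a continuous function. Hence
\begin{equation}\label{eq:hopf}
1_A(y)=1_A(z)\quad\text{if }y,z\in X\text{ are forward or backward asymptotic.}
\end{equation}

\begin{proposition}\label{pr:hopf}
Let $0<\delta<\delta_0$, and let $x\in U$ satisfy $d(x,\cS)\ge L\delta$. Then $1_A$ is a.e.\ constant on $B(x,\delta)\setminus Y_{L\delta}$.
\end{proposition}

\begin{proof}
We may assume that the set $E=X\cap B(x,\delta)\setminus Y_{L\delta}$ has positive measure. By Proposition \ref{pr:ks}(2), for a.e.\ $y'\in E$ the set $X$ has full volume in $V^u_{T^{-k}y'}$ for all $k\ge0$. Fix such a point $y'$ that also has a u-manifold $W'$ of size $L\delta$ as in Lemma \ref{le:size}. Since $X$ is invariant, $Z=W'\setminus X$ has zero volume in $W'$. For each $n>0$, the set
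\[
D_n=T^n\Big(W'\setminus\bigcup_{j=0}^nT^{-j}\cS\Big)
\]
is a $C^1$ submanifold in which $D_n\cap T^nZ$ has zero volume.

For a.e.\ $y\in E$, Lemma \ref{le:size} provides $n$ and an s-manifold $W$ of size $L\delta$ at $y$. By Lemma \ref{le:cross}, $W$ meets $W'$ transversally at a point $z$. If $z\in Z$, then $V^s_{T^ny}$ meets $D_n$ transversally at a point of $T^nZ$. By Proposition \ref{pr:ks}(3), for each $n$ this happens only for a null set of points $y$. So $z\in X$ for a.e.\ $y\in E$. The point $z$ is forward asymptotic to $y$ and backward asymptotic to $y'$. Therefore \eqref{eq:hopf} gives $1_A(y)=1_A(z)=1_A(y')$.
\end{proof}

\subsection{Finiteness of the perimeter}

\begin{proposition}\label{pr:perimeter}
The set $A\cap U$ has finite perimeter.
\end{proposition}

\begin{proof}
Let $\chi=1_{A\cap U}$ and $0<\delta<\delta_0$. Cover $M$ by finitely many balls $B(x_i,\delta/2)$. Let $Z_\delta$ be the union of $Y_{L\delta}$, of $\cS((L+1)\delta)$, and of the exceptional null sets of Proposition \ref{pr:hopf} for those $x_i$ to which it applies. By the Tail Bound, $\mu(Z_\delta)\le C_2\delta$ with $C_2$ independent of $\delta$.

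Suppose that $y,y'\notin Z_\delta$ and $d(y,y')<\delta/2$. Both points lie in some ball $B(x_i,\delta)$, and $d(x_i,\cS)\ge L\delta$. If this ball misses $U$, then $\chi(y)=\chi(y')=0$. Otherwise it is contained in $U$, and $\chi(y)=\chi(y')$ by Proposition \ref{pr:hopf}.

On a compact subset $C$ of a chart, there is $C_3$ such that $d(y,y+h)<C_3|h|$ for small $h\ne0$. Take $\delta=2C_3|h|$. Then $\chi(y+h)\ne\chi(y)$ only if $y$ or $y+h$ belongs to $Z_\delta$. Hence $\int_C|\chi(y+h)-\chi(y)|\,dy=O(|h|)$, and Proposition \ref{pr:gmt}(1) applies.
\end{proof}

\subsection{The boundary of an invariant set}\label{su:boundary}

The boundary of $A$ could lie entirely on singular orbits. We therefore need a growth estimate that holds at every point of $U_\infty$. For each $n\in\Z$, fix pieces and branches of $T^n$ (Lemma \ref{le:lip}).

\begin{lemma}\label{le:growth}
There is $c_0>0$ with the following property. Let $x\in U_\infty$ and $k\ge1$, and let $\nu$ be a unit covector at $x$. Then there are branches $\Phi_\pm$ of $T^{t_{\pm k}(x)}$, belonging to pieces that contain $x$, such that $|\det D_x\Phi_\pm|=1$ and
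\[
\|\nu\circ(D_x\Phi_+)^{-1}\|+\|\nu\circ(D_x\Phi_-)^{-1}\|\ge c_0\lambda^{-k}.
\]
\end{lemma}

\begin{proof}
Let $y$ be a point at which Lemma \ref{le:exponents} holds. Unit vectors $u\in E^u_y$ and $v\in E^s_y$ satisfy $2c\le\cQ(u)-\cQ(v)\le2q\|u-v\|$. So the projections of the splitting $T_yM=E^s_y\oplus E^u_y$ are bounded by a constant $C_4$ independent of $y$.

Put $n_\pm=t_{\pm k}(x)$. Choose such points $y_i\to x$ off the boundaries of the pieces of $T^{n_+}$ and $T^{n_-}$. After passing to a subsequence, they lie in the interior of one piece of $T^{n_+}$ and of one piece of $T^{n_-}$. These pieces contain $x$. Let $\Phi_\pm$ be their branches. Then $D_{y_i}\Phi_\pm=D_{y_i}T^{n_\pm}$, so $|\det D_x\Phi_\pm|=1$.

Since $U$ is open and $T$ is a homeomorphism, for large $i$ the orbit of $y_i$ is in $U$ at all the times $t_{-k}(x),\dots,t_k(x)$. Thus $n_+=t_l(y_i)$ and $n_-=t_{-l'}(y_i)$ with $l,l'\ge k$. By Lemma \ref{le:exponents}, the norms of $D_{y_i}\Phi_+$ on $E^s_{y_i}$ and of $D_{y_i}\Phi_-$ on $E^u_{y_i}$ are at most $K_0\lambda^{k-1}$.

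Take unit covectors $\nu_i\to\nu$ at $y_i$, and a unit vector $u=u^s+u^u$ at $y_i$ with $\nu_i(u)=1$. Then
\[
1\le|\nu_i(u^s)|+|\nu_i(u^u)|\le C_4K_0\lambda^{k-1}\sum_\pm\|\nu_i\circ(D_{y_i}\Phi_\pm)^{-1}\|.
\]
Let $i\to\infty$.
\end{proof}

\begin{proposition}\label{pr:zero}
$\cH(\partial_eA\cap U)=0$.
\end{proposition}

\begin{proof}
The set $\bigcup_{i=0}^{N-1}\partial_e(T^iA)$ is $T$-invariant, because $T$ is bi-Lipschitz. Let $\Gamma$ be its intersection with $U_\infty$. Then $T_U$ is a bijection of $\Gamma$. Each $T^iA$ is $T^N$-invariant, and its essential boundary agrees inside $U$ with that of $T^iA\cap U$. By Propositions \ref{pr:perimeter} and \ref{pr:gmt}(2), $\Gamma$ is countably rectifiable and $\cH(\Gamma)<\infty$.

For $n\in\Z$, let $\cJ_n$ be the density on $\Gamma$ of the measure $E\mapsto\cH(T^nE)$ with respect to $\cH$. Apply Proposition \ref{pr:gmt}(3) to the subsets of $\Gamma$ contained in one piece of $T^n$. There are only countably many pieces in all. So for $\cH$-a.e.\ $x\in\Gamma$,
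\[
\cJ_n(x)=|\det D_x\Phi|\,\|\nu_x\circ(D_x\Phi)^{-1}\|
\]
for every $n$ and every branch $\Phi$ of $T^n$ whose piece contains $x$. Lemma \ref{le:growth} then gives
\begin{equation}\label{eq:jac}
\cJ_{t_k(x)}(x)+\cJ_{t_{-k}(x)}(x)\ge c_0\lambda^{-k}\qquad\text{for $\cH$-a.e.\ }x\in\Gamma\text{ and all }k\ge1.
\end{equation}
On the other hand, $T_U^k$ is a bijection of $\Gamma$ for every $k\in\Z$. Therefore
\[
\int_\Gamma\cJ_{t_k(x)}(x)\,d\cH(x)=\sum_n\cH\big(T^n(\Gamma\cap\{t_k=n\})\big)=\cH(\Gamma).
\]
Integrating \eqref{eq:jac}, we find $2\cH(\Gamma)\ge c_0\lambda^{-k}\cH(\Gamma)$ for all $k\ge1$. Since $\cH(\Gamma)$ is finite, it is zero. By C2, the part of $\partial_eA$ in $U\setminus U_\infty$ is $\cH$-null as well.
\end{proof}

\subsection{Conclusion of the proof}

Let $U'$ be a connected component of $U$. By Proposition \ref{pr:ks}(4), some Bernoulli component $A$ meets $U'$ in a set of positive measure, and $T^NA=A$ for some $N$. By Propositions \ref{pr:perimeter}, \ref{pr:zero} and \ref{pr:gmt}(2), the function $1_A$ is a.e.\ constant on $U'$. Hence $U'\subset A$ (mod 0), and Theorem \ref{th:LET} is proved. \qed

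\section{Proof of the theorem on linked twist maps}\label{se:ltm}

Let $T=G\circ F$ be as in Theorem \ref{th:LTM}. We verify the hypotheses of Corollary \ref{co:LET}(1) for
\[
U=\innt P\cap\innt R.
\]
Let $\mathcal C$ be the finite union of the boundary circles of $P$ and $R$ and of the circles that separate the intervals on which $f$ and $g$ are $C^2$. Set $\cS_0=\mathcal C\cup F^{-1}\mathcal C$ and $\cS=\cS_0\cup T\cS_0$. This set is thin. It contains $\partial U$, the boundaries of the pieces of $T$, and their images.

\subsection{Excursions}

Let $z_0\in U$. The map $F$ rotates the circle of $P$ through $z_0$, and every point is recurrent under a rotation. So there is a least $n\ge1$ with $z_1=F^nz_0\in\innt R$, and $z_1\in U$. Similarly, there is a least $k\ge1$ with $z_2=G^kz_1\in\innt P$, and $z_2\in U$. Since $F$ is the identity off $\innt P$ and $G$ is the identity off $\innt R$,
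\begin{equation}\label{eq:orbit}
T^jz_0=F^jz_0\quad(0\le j<n),\qquad T^{n+i-1}z_0=G^iF^nz_0\quad(1\le i\le k).
\end{equation}
Hence $z_0$ first returns to $U$ at time $n+k-1$, at the point $z_2$. The same reasoning applies to $T^{-1}=F^{-1}\circ G^{-1}$, with the roles of $P$ and $R$ exchanged. Thus $U_\infty=U$, and C2 holds.

Suppose now that the orbit segment from $z_0$ to $z_2$ avoids $\cS$. Its intermediate points lie outside $R$ in the first range of \eqref{eq:orbit}, and outside $P$ in the second. So \eqref{eq:orbit} holds with the same $n$ and $k$ in a neighborhood of $z_0$, and may be differentiated.

Let $u_0\in T_{z_0}M$, $u_1=DF^nu_0$ and $u_2=DG^ku_1$. Since $F$ preserves $I$ and $G$ preserves $J$, we may write
\[
\zeta=dJ(u_0),\quad\xi=dI(u_0)=dI(u_1),\quad\zeta'=dJ(u_1)=dJ(u_2),\quad\xi'=dI(u_2).
\]
We have $d\theta(u_1)=d\theta(u_0)+nf'\xi$ and $d\varphi(u_2)=d\varphi(u_1)+kg'\zeta'$. With $b_i=b(z_i)$, formula \eqref{eq:ab} turns these relations into
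\begin{equation}\label{eq:rec}
b_1\zeta'-b_0\zeta=\sigma\xi,\qquad b_2\xi'-b_1\xi=\tau\zeta',
\end{equation}
where
\[
\sigma=nf'+a_P(z_0)-a_P(z_1),\qquad\tau=-kg'+a_R(z_2)-a_R(z_1).
\]
As $\alpha,\beta>0$ and $n,k\ge1$, we have $|\sigma|\ge\alpha$ and $|\tau|\ge\beta$. Moreover, $\sigma$ has the sign of $f'$, and $\tau$ has the sign of $-g'$.

\subsection{Sufficiency and contraction}

On the compact set $P\cap R$, the norm $(dI^2+dJ^2)^{1/2}$ is uniformly equivalent to $\|\cdot\|$. To obtain \eqref{eq:suff}, it is therefore enough to bound $\cQ(u_2)-\cQ(u_0)$ from below by a fixed positive multiple of $\xi^2+\zeta^2+\xi'^2+\zeta'^2$.

Case (i). Let $s=\pm1$ be the common sign of $f'$ and $-g'$, and let $\ep=\min\{\alpha,\beta\}/2$. Define
\[
\cQ(u)=s\,b\,dI(u)\,dJ(u)+\ep\big(dI(u)^2-dJ(u)^2\big).
\]
This form is continuous and non-degenerate on $P\cap R$. By \eqref{eq:rec},
\[
b_2\xi'\zeta'-b_0\xi\zeta=(b_2\xi'-b_1\xi)\zeta'+(b_1\zeta'-b_0\zeta)\xi=\tau\zeta'^2+\sigma\xi^2.
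\]
Therefore
\begin{align*}
\cQ(u_2)-\cQ(u_0)&=(|\sigma|-\ep)\xi^2+(|\tau|-\ep)\zeta'^2+\ep(\xi'^2+\zeta^2)\\
&\ge\ep(\xi^2+\zeta^2+\xi'^2+\zeta'^2).
\end{align*}

Case (ii). Let $\vartheta=4\max b^2/(\alpha\beta)<1$, and define
\[
\cQ(u)=\alpha\,dI(u)^2-\beta\,dJ(u)^2.
\]
Squaring \eqref{eq:rec} gives $\alpha^2\xi^2\le2(\max b^2)(\zeta^2+\zeta'^2)$ and $\beta^2\zeta'^2\le2(\max b^2)(\xi^2+\xi'^2)$. Equivalently,
\[
2\alpha\xi^2\le\vartheta\beta(\zeta^2+\zeta'^2),\qquad2\beta\zeta'^2\le\vartheta\alpha(\xi^2+\xi'^2).
\]
With $\Sigma=\alpha(\xi^2+\xi'^2)+\beta(\zeta^2+\zeta'^2)$, we obtain
\[
\cQ(u_2)-\cQ(u_0)=\Sigma-2\alpha\xi^2-2\beta\zeta'^2\ge(1-\vartheta)\Sigma.
\]
So the section $(U,\cS,\cQ)$ is sufficient in both cases.

We turn to C1. In the coordinates $(\theta,I)$, the components of $DF^ju_0$ are affine functions of $j$. Hence $\|DF^ju_0\|\le C(\|u_0\|+\|u_1\|)$ for $0\le j\le n$, with $C$ independent of the excursion. In the same way, $\|DG^iu_1\|\le C(\|u_1\|+\|u_2\|)$ for $0\le i\le k$. Finally $dI(u_1)=dI(u_0)$ and $dJ(u_1)=dJ(u_2)$, so $\|u_1\|\le C(\|u_0\|+\|u_2\|)$. In view of \eqref{eq:orbit}, this proves C1.

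\subsection{Conclusion of the proof}

It remains to show that $\Omega$ is connected and has full measure in $P\cup R$.

Take an annulus of $P$ and an annulus of $R$ that intersect. Since $dI\wedge dJ\ne0$, the map $(I,J)$ is a local homeomorphism from their compact intersection to the rectangle $[I_0,I_1]\times[J_0,J_1]$. It is thus a finite covering, and each component of the intersection is mapped homeomorphically onto the rectangle. Call the interiors of these components \emph{squares}. Their union is $U$. Every annulus contains a square, because $P\cup R$ is connected. Every interior circle of an annulus meets all the squares in that annulus.

Call an interior circle \emph{irrational} if the twist acts on it as an irrational rotation. The functions $f$ and $g$ are piecewise strictly monotone, so all but countably many circles are irrational. If $z$ lies on an irrational circle of $P$, there is a least $j\ge0$ with $F^{-j}z\in\innt R$. Since $T^{-1}=F^{-1}$ off $\innt R$, we get $T^{-j}z=F^{-j}z\in U$. If $z$ lies on an irrational circle of $R$, there is a least $j\ge0$ with $G^jz\in\innt P$, and then $T^jz=G^jz\in U$.

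Thus the union $\Omega_0$ of the squares and the irrational circles is contained in $\Omega$, and it has full measure in $P\cup R$. The squares and the irrational circles of a single annulus form a connected set, and two annuli that meet share a square. Hence $\Omega_0$ is connected. It is dense in the open set $\Omega\subset P\cup R$, so $\Omega$ is connected too. Theorem \ref{th:LTM} now follows from Corollary \ref{co:LET}(1). \qed

\end{document}
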